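\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\bZ{{\mathbb Z}} \def\bR{{\mathbb R}} \def\bT{{\mathbb T}}
\def\sL{{\mathcal L}} \def\sE{{\mathcal E}} \def\sH{{\mathcal H}}
\def\eps{\varepsilon} \def\vp{\varphi} \def\pd{\partial}
\def\Gam{\Gamma} \def\be{\overline\eta}
\def\dv{\mathop{\rm div}} \def\Var{\mathop{\rm Var}\nolimits}
\def\Osc{\mathop{\rm Osc}}
\def\med{\medskip\noindent}
\def\proof{\medskip\noindent{\sl Proof. }}
\def\qed{\hfill$\square$\bigskip}

\begin{document}

\title{\bf H\"older Continuity and Conservation of Local Equilibrium
for Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
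We study exclusion processes with speed change which are reversible for
the Bernoulli measures. Their hydrodynamic limit is known as a law of
large numbers for spatial averages. We prove a regularity estimate of
De Giorgi--Nash type for these systems, and deduce that local equilibrium
holds at each individual site and time, in every dimension, with no
gradient, monotonicity or duality assumption. We also identify all
invariant measures with non-degenerate density.
\end{abstract}

\section{Introduction}

A configuration of the lattice gas is an element $\eta$ of
$\Omega=\{0,1\}^{\bZ^d}$, $d\ge1$; general references for the model are
\cite{KL,Sp}. For a nearest neighbour edge $e$ let $\eta^e$ be $\eta$ with
the values at the two ends of $e$ exchanged, and put
$\nabla_eF(\eta)=F(\eta^e)-F(\eta)$. Fix $K,R\ge1$, and let $N(e)$ be the
set of sites within $\ell^\infty$ distance $R$ of an end of $e$. The
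generator is
$$ \sL F=\sum_e c_e\nabla_eF, $$
where the rates satisfy
\begin{equation}\label{rates}
 K^{-1}\le c_e\le K,\qquad c_e(\eta^e)=c_e(\eta),\qquad
 c_e \hbox{ depends only on }\eta|_{N(e)}.
\end{equation}
The second condition makes every Bernoulli product measure $\nu_\rho$,
$0\le\rho\le1$, reversible. We write $\tau_x$ for the shifts,
$\be(U)=|U|^{-1}\sum_{x\in U}\eta(x)$ and $\chi(\rho)=\rho(1-\rho)$. A
function on $\Omega$ is {\sl local} if it depends on finitely many sites.

Suppose for the moment that the rates are translation invariant. Let
$\eta^N$ be the process on the torus $(\bZ/N\bZ)^d$, started from the
product measure with densities $\rho_0(x/N)$, where
$\rho_0:\bT^d\to(0,1)$ is smooth. Funaki, Uchiyama and Yau \cite{FUY} (see
also \cite{VY}) proved that for each $t>0$ and continuous $\vp$
\begin{equation}\label{hydro}
 N^{-d}\sum_x\vp(x/N)\,\eta^N_{N^2t}(x)\longrightarrow
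 \int\vp(y)\rho(t,y)\,dy\qquad\hbox{in probability},
\end{equation}
where $\rho$ solves $\pd_t\rho=\dv(\hat D(\rho)\nabla\rho)$ with initial
value $\rho_0$, and $\hat D$ is the Green--Kubo diffusion matrix. They
assume that $\rho$ is smooth, which holds since $\hat D$ is smooth
\cite{Be}. By the maximum principle $\rho$ takes values in $(0,1)$. A rate
of convergence in \eqref{hydro} was obtained in \cite{FGW}.

The hydrodynamic limit was originally formulated as a stronger statement,
the {\sl conservation of local equilibrium}: the law of the configuration
near the site $x$ at time $N^2t$ should be close to $\nu_{\rho(t,x/N)}$.
(See \cite{DIPP}, and Chapters 1 and 9 of \cite{KL}.) This is known for
systems with a dual process, such as simple exclusion, and for attractive
systems \cite{La}. For general rates the entropy methods of
\cite{GPV,Y1,FUY} give it only after averaging over $x$. They bound the
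total Dirichlet form by $O(N^{d-2})$. This can control a single site when
$d=1$ (see \cite{ELS} for stationary states), but it does not when
$d\ge2$. To our knowledge the problem has remained open there for general
rates. Our main result solves it.

\begin{theorem}\label{thm:cle}
Let $d\ge1$, let the rates be translation invariant and satisfy
\eqref{rates}, and let $\eta^N$ and $\rho$ be as above. Then for every
local function $F$ and $0<T_1<T_2<\infty$,
\begin{equation}\label{cle}
 \lim_{N\to\infty}\ \sup_{T_1\le t\le T_2}\ \max_x
 \Big|E\,F(\tau_x\eta^N_{N^2t})-\nu_{\rho(t,x/N)}(F)\Big|=0 .
\end{equation}
\end{theorem}

The statement \eqref{cle} is related to \eqref{hydro} as a local limit
theorem is related to a central limit theorem. Our strategy is the one
used by Barlow and Hambly \cite{BH} for random walk on a percolation
cluster: a Harnack inequality gives H\"older continuity, and this turns
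weak convergence into pointwise convergence. No Harnack inequality is
available on $\Omega$. Instead we show that every rescaled limit of the
density, however small its amplitude, solves a uniformly parabolic
equation with measurable coefficients, to which Moser's Harnack inequality
applies. The ellipticity comes from the entropy balance alone, so neither
translation invariance nor the non-gradient method is needed.

To state the resulting estimate, let $B_r=[-r,r)^d\cap\bZ^d$. The law $P$
of a c\`adl\`ag $\Omega$-valued process $(\eta_t,\,-L^2\le t\le0)$ is a
{\sl solution in $B_L$} if $F(\eta_t)-\int_{-L^2}^t\sL F(\eta_s)\,ds$ is a
martingale for every $F$ which depends only on $\eta|_{B_L}$. Nothing is
assumed about the initial law, or about the dynamics outside $B_L$. Let
$H_U(t;\rho)$ be the relative entropy of the law of $\eta_t|_U$ with
respect to $\nu_\rho$, and set
\begin{equation}\label{Edef}
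 \sE(L,\rho)=L^{-d-2}\int_{-L^2}^0H_{B_L}(t;\rho)\,dt .
\end{equation}
We call a number {\sl dyadic} if it is an integer power of $2$.

\begin{theorem}\label{thm:main}
Assume \eqref{rates}. Let $\delta\in(0,\frac12)$, and let $F$ be local
with $|F|\le1$. There exist $\alpha,\beta,C>0$, depending only on
$d,K,R,\delta$ and the support of $F$, such that the following hold for
every solution $P$ in $B_L$.\\
(a) For $\rho\in[\delta,1-\delta]$,
\begin{equation}\label{mvi}
 |E\,F(\eta_0)-\nu_\rho(F)|\le C\big(\sE(L,\rho)^{1/2}+L^{-\beta}\big).
\end{equation}
(b) Let $\sigma\le\frac18$ and $L$ be dyadic, and put
$\Theta=\be_0(B_{\sigma L})$. There exists $L_0$, depending on $\sigma$
and the parameters above, such that if $L\ge L_0$ then
\begin{equation}\label{creation}
 |E\,F(\eta_0)-E\,\nu_\Theta(F)|\le C\sigma^\alpha
 +2P\big(\Theta\notin[\delta,1-\delta]\big).
\end{equation}
\end{theorem}

Part (a) is a mean value inequality. Part (b) says that local equilibrium
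is created at a prescribed site from an arbitrary initial state.

As an application we obtain a Liouville theorem for the process on $\bZ^d$.
Its invariant measures are known for constant rates \cite[Chapter
VIII]{Li}. For general rates the free energy method treats translation
invariant measures \cite{Ge}, while the argument of Holley and Stroock
\cite{HS}, which removes this restriction, requires $d\le2$.

\begin{theorem}\label{thm:inv}
Let $d\ge1$ and assume \eqref{rates}. Let $\mu$ be an invariant measure for
the process on $\bZ^d$ such that
$\liminf_{k\to\infty}\chi(\be(B_k))>0$, $\mu$-a.s. Then $\mu$ is a mixture
of the measures $\nu_\rho$.
\end{theorem}

\med{\bf Remark.} The constants in Theorem \ref{thm:main} come from a
compactness argument, and we have no control of them as $\delta\to0$. For
this reason the densities $0$ and $1$ are excluded from all our results.
We also do not treat reversible Gibbs measures other than product measures.

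\medskip
Several ingredients come from earlier work. The use of entropies of
marginals in nested boxes goes back to \cite{HS} and to Fritz \cite{Fr}.
Proposition \ref{prop:cac} is a version of their estimates in which the
flux through the boundary is bounded by entropy rather than by volume. A
Caccioppoli inequality for particle systems in an $L^2$ setting appears in
\cite{GGM}. The iteration over scales by compactness is that of Avellaneda
and Lin \cite{AL}.

Section 2 contains the entropy estimates; the proof of the main one is
given in the Appendix. In Section 3 we derive the parabolic equation and
the H\"older estimate. Section 4 iterates this estimate and proves Theorem
\ref{thm:main}. Theorems \ref{thm:cle} and \ref{thm:inv} are deduced in
Sections 5 and 6.

Constants $c,C$ may vary from line to line. Unless we say otherwise they
depend only on $d,K,R$ and, when these are present, on $\delta$ and the
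support of $F$.

\section{Entropy and Dirichlet form bounds}

In this section $L\ge16(R+1)$ is an integer. We will condition the process
on events which involve its whole path, and so we make the following
definition.

\med{\bf Definition.} Let $\kappa\ge1$. A probability law $Q$ on paths is
{\sl $\kappa$-tame in $B_L$} if $Q\le e^\kappa P$ for some solution $P$ in
$B_L$.

\medskip
Such a law is also $\kappa$-tame in every smaller space-time cylinder. Let
$G_t(\eta)$ be Lipschitz in $t$ and depend only on $\eta|_{B_L}$. The
exponential martingale of $G$ has mean $1$ under $P$, and hence mean at
most $e^\kappa$ under $Q$. So by Jensen's inequality, for $s<t$,
\begin{equation}\label{mart}
 E_Q\big[G_t(\eta_t)-G_s(\eta_s)\big]\le\kappa+\int_s^t
 E_Q\Big[\Big(\pd_{t'}G_{t'}+\sum_ec_e\big(e^{\nabla_eG_{t'}}-1\big)\Big)
 (\eta_{t'})\Big]dt'.
\end{equation}

All the following quantities, and also $\sE(L,\rho)$, refer to $Q$. For
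finite $U$ let $\mu^U_t$ be the law of $\eta_t|_U$, and let
$u_t(x)=E_Q\eta_t(x)$. For $p:\bZ^d\to(0,1)$ let $\nu_p$ be the product
measure with densities $p(x)$, and let $H_U(t;p)=H(\mu^U_t|\nu_p^U)$. Let
$I_U(t)$ be the relative entropy of $\mu_t^U$ with respect to the product
of its one-site marginals. We orient each edge $e=\{x,y\}$ so that $y-x$
is a coordinate vector, write $\pd_e\lambda=\lambda(y)-\lambda(x)$ for
functions $\lambda$ on $\bZ^d$, and define
\begin{align*}
 J_e(t)&=E_Q\big[c_e(\eta_t)(\eta_t(x)-\eta_t(y))\big],\\
 D_{e,U}(t)&=\sum_{\xi\in\{0,1\}^U}
 \Big(\sqrt{\mu^U_t(\xi^e)}-\sqrt{\mu_t^U(\xi)}\Big)^2,
 \qquad D_U=\sum_{e\subset U}D_{e,U}.
\end{align*}
The quantities $H_U$, $I_U$ and $D_{e,U}$ increase with $U$. We also have
the standard relations
\begin{equation}\label{split}
 H_U(t;p)=I_U(t)+\sum_{x\in U}h\big(u_t(x)|p(x)\big),\qquad
 2(q-p)^2\le h(q|p)\le\frac{(q-p)^2}{\chi(p)},
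\end{equation}
where $h$ is the relative entropy of two Bernoulli laws.

We use the logarithmic Sobolev inequality for the exclusion process
\cite{Y2,CMR}. It states that if $b$ is a cube of side $k$, and $\mu$ is a
probability on the configurations in $b$ with a given number of particles,
then, with $C=C(d)$,
\begin{equation}\label{lsi}
 H(\mu\,|\,\hbox{uniform})\le Ck^2\sum_{e\subset b}\sum_\xi
 \big(\sqrt{\mu(\xi^e)}-\sqrt{\mu(\xi)}\big)^2 .
\end{equation}

\begin{lemma}\label{lem:el}
(a) Let $Y$ be a function of the path with at most $M$ values, and let
$Q_y=Q(\,\cdot\,|Y=y)$. Then
$\sum_yQ(Y=y)H^{Q_y}_U(t;p)\le H^Q_U(t;p)+\log M$.\\
(b) If $e=\{x,y\}$ and $N(e)\subset U$ then, with $C=C(K)$,
$$ (\pd_eu_t)^2+J_e(t)^2\le
 C\,\chi\Big(\frac{u_t(x)+u_t(y)}2\Big)D_{e,U}(t). $$
(c) Let $U$ be a disjoint union of $M$ cubes $b$ of side $k$, and let $p$
be equal to a constant $p_b$ on each of them. Then
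$$ H_U(t;p)\le Ck^2D_U(t)+k^d\sum_b\frac{E_Q(\be_t(b)-p_b)^2}{\chi(p_b)}
 +M\log(k^d+1). $$
\end{lemma}

\proof (a) The difference of the two entropy terms is the mutual
information of $Y$ and $\eta_t|_U$.

(b) By \eqref{rates},
$J_e=\frac12\sum_\xi c_e(\xi)(\xi(x)-\xi(y))(\mu(\xi)-\mu(\xi^e))$, where
$\mu=\mu^U_t$. So Cauchy--Schwarz gives
$J_e^2\le K^2D_{e,U}\,Q(\eta_t(x)\ne\eta_t(y))$. The last probability is
at most $2\min(\bar u,1-\bar u)\le4\chi(\bar u)$, where $\bar u$ is the
mean of $u_t(x)$ and $u_t(y)$. The same argument with $c_e=1$ bounds
$\pd_eu_t$.

(c) Condition on the numbers of particles in the cubes. Under this
conditioning $\nu_p$ becomes a product of uniform measures. By
\eqref{lsi} and tensorization, the mean conditional entropy is at most
$Ck^2D_U$. The relative entropy of the particle numbers is at most the
mean of minus the logarithm of their $\nu_p$-probability. Since
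$\nu_p(\be(b)=q)\ge(k^d+1)^{-1}e^{-k^dh(q|p_b)}$ for each possible value
$q$, the result follows from \eqref{split}. \qed

Our basic estimate is the following Caccioppoli inequality. Let $r_e$ be
the least integer $r$ with $N(e)\subset B_r$, and set
$\psi_e=(1-r_e/L)_+^{d+1}$ and $\gamma_0=1/(12(R+1))$.

\begin{proposition}\label{prop:cac}
Let $Q$ be $\kappa$-tame in $B_L$. Let $p:\bZ^d\to[\delta,1-\delta]$ and
$\lambda=\log(p/(1-p))$, and suppose that $|\pd_e\lambda|\le g\le1$ for
$e\subset B_L$. Then for $0<\gamma\le\gamma_0$ and $-L^2\le s<t\le0$,
\begin{align}\label{cac}
 c_0H_{B_{L/2}}(t;p)&+\int_s^t\Big(c_0D_{B_{L/2}}
 +\sum_e\psi_eJ_e\,\pd_e\lambda\Big)dt'\\
 &\le H_{B_L}(s;p)+\frac C{L^2}\int_s^tH_{B_L}(t';p)\,dt'
 +C(\gamma+L^{-2})g^2L^{d+2}+\frac{C\kappa}\gamma.\nonumber
\end{align}
The constant $c_0>0$ depends only on $d,K,R$, and not on $\delta$.
\end{proposition}

See the Appendix for the proof. Taking $p$ constant and
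$\gamma=\gamma_0$, and averaging over $s\in[-L^2,-L^2/2]$, we obtain:

\begin{corollary}\label{cor:cac}
Let $Q$ be $\kappa$-tame in $B_L$, $\rho\in[\delta,1-\delta]$, and
$A^2=\sE(L,\rho)+\kappa L^{-d}$. Then
$$ \sup_{-L^2/4\le t\le0}H_{B_{L/2}}(t;\rho)
 +\int_{-L^2/4}^0D_{B_{L/2}}(t)\,dt\le CA^2L^d. $$
\end{corollary}

\begin{lemma}\label{lem:time}
In the setting of Corollary \ref{cor:cac} suppose that $\kappa\le L^d$,
and let $s,t\in[-L^2/4,0]$.\\
(a) Let $\vp$ be supported in $[-\frac14,\frac14]^d$, with Lipschitz
constant $M$, and let $\vp_L(x)=\vp(x/L)$. Then
\begin{equation}\label{cont}
 L^{-d}\Big|\sum_x\vp_L(x)(u_t(x)-u_s(x))
 -\int_s^t\sum_eJ_e\,\pd_e\vp_L\,dt'\Big|\le CM(\kappa L^{-d})^{1/2}.
\end{equation}
(b) Let $b\subset B_{L/4}$ be a cube of side $\sigma L$, and
$1/L\le\tau\le1$. Then
\begin{equation}\label{modulus}
 |E_Q\be_t(b)-E_Q\be_s(b)|\le\frac C{\sigma^d}\Big(A\tau^{1/2}
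 +\frac{A|t-s|^{1/2}}{\tau L}+\frac{(\kappa L^{-d})^{1/2}}\tau\Big).
\end{equation}
\end{lemma}

\proof (a) Use \eqref{mart} with $G=\pm\vartheta\sum_x\vp_L(x)\eta(x)$,
where $\vartheta=M^{-1}(\kappa L^{-d})^{1/2}$. We have
$\nabla_eG=\pm\vartheta\,\pd_e\vp_L\,(\eta(x)-\eta(y))$ and
$|\nabla_eG|\le\vartheta M/L\le1$. As $e^z-1\le z+z^2$ for $|z|\le1$, the
left side of \eqref{cont} is at most
$(\kappa+C\vartheta^2M^2L^d)/(\vartheta L^d)$.

(b) Choose $\vp$ with $0\le\vp\le1$ and $M=C/\tau$, so that $\vp_L$
vanishes off $b$ and differs from $1_b$ at no more than $C\tau L^d$ sites.
By \eqref{split} and Corollary \ref{cor:cac},
$\sum_{x\in B_{L/2}}(u_t(x)-\rho)^2\le CA^2L^d$, and likewise at time $s$.
So replacing $1_b$ by $\vp_L$ gives the first term in \eqref{modulus}. By
Lemma \ref{lem:el}(b), Corollary \ref{cor:cac} and Cauchy--Schwarz, the
integral in \eqref{cont} is at most $CMA|t-s|^{1/2}L^{d-1}$ in absolute
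value. Part (a) now gives the other two terms. \qed

\section{H\"older continuity}

Write $\Gam_r=(-r^2,0)\times(-r,r)^d$. We use the following consequence of
Moser's parabolic Harnack inequality \cite{Mo}. Let ${\bf A}(t,x)$ be a
measurable symmetric matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$.
Let $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ be a weak solution of
$\pd_tv=\dv({\bf A}\nabla v)$ in $\Gam_{1/4}$. Then $v$ has a version which
is continuous on the closure of $\Gam_{1/8}$, and there are
$\alpha,C>0$, depending only on $d$ and $\Lambda$, such that
\begin{equation}\label{moser}
 \sup_{\Gam_{1/8}}|v|+\sigma^{-\alpha}\Osc_{\Gam_\sigma}v
 \le C\|v\|_{L^2(\Gam_{1/4})},\qquad0<\sigma\le\tfrac18 .
\end{equation}

The next definition describes laws under which the density profile has
been fixed by conditioning.

\med{\bf Definition.} Let $L\ge2^n$ be dyadic, and divide $B_L$ into cubes
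of side $2^{-n}L$. We say $Q$ is {\sl $n$-resolved at scale $L$} if the
number of particles in each of these cubes, at each time in
$4^{-n}L^2\bZ\cap[-L^2,0]$, is $Q$-a.s.\ constant.

\medskip
Consider a sequence of systems, each with its own rates satisfying
\eqref{rates}. Suppose that $Q_n$ is $\kappa_n$-tame in $B_{L_n}$ and
$n$-resolved at scale $L_n$, and that $\rho_n\in[\delta,1-\delta]$ and
$a_n\in(0,2^d]$ satisfy
\begin{equation}\label{seq}
 \sE(L_n,\rho_n)\le a_n^2,\qquad
 \frac{\kappa_n+\log L_n}{a_n^2L_n^d}\to0 .
\end{equation}
We abbreviate $L_n$ to $L$, and set
$$ v_n(t,x)=a_n^{-1}\big(u_{L^2t}(\lfloor Lx\rfloor)-\rho_n\big). $$

\begin{proposition}\label{prop:comp}
Along a subsequence the following hold.\\
(a) $v_n\to v$ in $L^2(\Gam_{1/4})$, with $\|v\|_{L^2}\le C$. The average
of $v_n(t,\cdot)$ over any cube of the dyadic grids in
$[-\frac14,\frac14)^d$ converges uniformly in $t\in[-\frac1{16},0]$.\\
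(b) $a_n^{-2}L^{-d-2}\int_{-L^2/16}^0I_{B_{L/4}}(t)\,dt\to0$.\\
(c) $v$ is a weak solution of an equation $\pd_tv=\dv({\bf A}\nabla v)$ as
above, with $\Lambda=\Lambda(d,K,R)$.
\end{proposition}

\proof We may assume that $\rho_n\to\rho$ and $a_n\to a\ge0$.

\smallskip\noindent{\it Step 1: compactness.}
Let $g_n(t,x)$ and $j_n(t,x)$ be the vectors whose $i$th components are
$(L/a_n)\pd_eu_{L^2t}$ and $(L/a_n)J_e(L^2t)$, where $e$ is the edge from
$\lfloor Lx\rfloor$ in direction $i$. By Corollary \ref{cor:cac},
\eqref{split} and Lemma \ref{lem:el}(b), on $\Gam_{1/4}$ the functions
$v_n$ are bounded in $L^\infty_tL^2_x$, and $g_n,j_n$ are bounded in
$L^2$. By \eqref{modulus} and \eqref{seq}, the average of $v_n$ over a
fixed cube is asymptotically equicontinuous in $t$. So along a subsequence
all the dyadic averages converge uniformly. By the discrete Poincar\'e
inequality, $v_n$ is within $C\sigma$ in $L^2$ of its averages over the
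cubes of side $\sigma$. This proves (a).

Along a further subsequence $g_n\to\nabla v$ and $j_n\to j$ weakly in
$L^2$. Dividing \eqref{cont} by $a_n$ and using \eqref{seq},
\begin{equation}\label{conslaw}
 \pd_tv+\dv j=0\qquad\hbox{in }\Gam_{1/4}.
\end{equation}

\smallskip\noindent{\it Step 2: concentration.}
Fix a dyadic $\sigma\le\frac14$, and divide $B_{L/4}$ into cubes $b$ of
side $\sigma L$. We claim that
\begin{equation}\label{var}
 \max_b\ \sup_{-L^2/4\le t\le0}\Var_{Q_n}\be_t(b)=o(a_n^2).
\end{equation}
Given $t$, choose $s\in4^{-n}L^2\bZ\cap[-L^2/4,0]$ with
$|t-s|\le4^{-n}L^2$. For large $n$ the variable $\be_s(b)$ is a.s.\
constant. Now condition $Q_n$ on the value $q$ of $\be_t(b)$. There are at
most $L^d+1$ values, so those of probability less than $L^{-3d}$ have
total probability $O(L^{-2d})=o(a_n^2)$. For any other value the
conditioned law is $(\kappa_n+3d\log L)$-tame, and for this law the left
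side of \eqref{modulus} equals $|q-\be_s(b)|$. By Lemma \ref{lem:el}(a)
and \eqref{seq}, the mean over $q$ of the corresponding $A^2$ is at most
$2a_n^2$ for large $n$. Squaring \eqref{modulus} and averaging over $q$,
$$ E_{Q_n}\big(\be_t(b)-\be_s(b)\big)^2\le
 C\sigma^{-2d}a_n^2\big(\tau+\tau^{-2}o(1)\big)+o(a_n^2), $$
uniformly in $t$ and $b$. As $\tau>0$ is arbitrary, \eqref{var} follows.

\smallskip\noindent{\it Step 3: proof of (b).}
Let $0<\eps<\delta/2$. Apply Lemma \ref{lem:el}(c) at time $t$, taking
$p_b$ to be the point of $[\eps,1-\eps]$ nearest to $E_{Q_n}\be_t(b)$.
Then
$$ E_{Q_n}(\be_t(b)-p_b)^2/\chi(p_b)\le
 C\eps^{-1}\Var_{Q_n}\be_t(b)+C\eps, $$
and the last term can be omitted if $p_b=E_{Q_n}\be_t(b)$. If $a=0$ this
is the case for all large $n$, since
$|E_{Q_n}\be_t(b)-\rho_n|\le C\sigma^{-d/2}a_n$. Now $I_U\le H_U(t;p)$ by
\eqref{split}. So Corollary \ref{cor:cac}, \eqref{var} and \eqref{seq}
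show that the upper limit of the expression in (b) is at most $C\sigma^2$
if $a=0$, and at most $C\sigma^2+C\eps a^{-2}$ if $a>0$. Let
$\eps,\sigma\to0$.

\smallskip\noindent{\it Step 4: an energy inequality.}
Let $\varrho=\rho+av$, which takes values in $[0,1]$, and set
$$ W=\frac{|\nabla v|^2+|j|^2}{\chi(\varrho)}, $$
with $0/0=0$. After rescaling, the factor $\chi(\cdot)$ in Lemma
\ref{lem:el}(b) converges in measure to $\chi(\varrho)$. Call this factor
$\chi_n$. For $\eps>0$ each component of $(\chi_n+\eps)^{-1/2}j_n$
converges weakly to that of $(\chi(\varrho)+\eps)^{-1/2}j$, and the same
holds for $g_n$. Using lower semicontinuity and letting $\eps\to0$, we see
that for any cylinder $\Gam'\subset\Gam_{1/4}$,
\begin{equation}\label{lsc}
 \int_{\Gam'}W\le C(K)\liminf_{n}\,a_n^{-2}L^{-d}\int D_{U_n}(t)\,dt .
\end{equation}
Here the time integral is over the interval corresponding to $\Gam'$, and
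$U_n$ is any box containing $N(e)$ for all the edges corresponding to
$\Gam'$. In particular $W\in L^1(\Gam_{1/4})$, so $\nabla v=j=0$ a.e.\ on
$\{\chi(\varrho)=0\}$.

Let $z=(t_0,x_0)$, and suppose that the closure of $z+\Gam_r$ lies in
$\Gam_{1/4}$. Let $w=w(x)$ be affine, with
$\rho+aw\in[2\delta',1-2\delta']$ on this cylinder for some $\delta'>0$.
We apply Proposition \ref{prop:cac} in the lattice cylinder of radius
$\lfloor rL\rfloor$ with top at $(L^2t_0,\lfloor Lx_0\rfloor)$. We take
$p(x)=\rho_n+a_nw(x/L)$ in its base, and extend $p$ with values in
$[\delta',1-\delta']$. Then $g=O(a_n/L)$, and $(L/a_n)\pd_e\lambda$
converges uniformly to the appropriate component of
$\nabla w/\chi(\rho+aw)$.

In \eqref{cac} let $t$ be the top time, drop the first term, average over
$s$ in the earlier half of the time interval, and divide by $a_n^2L^d$. By
\eqref{split}, (a) and (b), the entropy terms on the right have upper
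limit at most $C'r^{-2}\int_{z+\Gam_r}(v-w)^2$, where $C'$ depends on
$\delta'$. The remaining terms on the right have upper limit $O(\gamma)$.
Letting $n\to\infty$ and then $\gamma\to0$, and using \eqref{lsc}, we
obtain
\begin{equation}\label{energy}
 c_1\int_{z+\Gam_{r/4}}W
 +\int_{z+\Gam_r}\Psi\Big(\frac{t-t_0}{r^2},\frac{x-x_0}r\Big)
 \frac{j\cdot\nabla w}{\chi(\rho+aw)}
 \le\frac{C'}{r^2}\int_{z+\Gam_r}(v-w)^2 .
\end{equation}
Here $\Psi(t,x)=\min(1,2+2t)(1-|x|_\infty)^{d+1}$, and $c_1>0$ depends
only on $d,K,R$.

\smallskip\noindent{\it Step 5: ellipticity.}
Let $z$ be a Lebesgue point, with respect to the cylinders $z+\Gam_r$, of
$W$ and (in the $L^2$ sense) of $v$, $\nabla v$ and $j$. Suppose that
$0<\varrho(z)<1$. Let $w_r$ be the affine function of $x$ with gradient
$\nabla v(z)$ which has the same mean over $z+\Gam_r$ as $v$. Then
$\rho+aw_r\to\varrho(z)$ uniformly on $z+\Gam_r$, so one $\delta'$ serves
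for all small $r$. By \eqref{conslaw},
$\pd_t(v-w_r)+\dv(j-j(z))=0$. So the parabolic Poincar\'e inequality gives
$$ r^{-2}\int_{z+\Gam_r}(v-w_r)^2\le C\int_{z+\Gam_r}
 \big(|\nabla v-\nabla v(z)|^2+|j-j(z)|^2\big)=o(r^{d+2}). $$
(For this inequality, apply the usual Poincar\'e inequality at each time,
and use the equation to compare smoothly weighted spatial means at
different times.) Dividing \eqref{energy} by $r^{d+2}$ and letting
$r\to0$,
\begin{equation}\label{ellip}
 -j\cdot\nabla v\ge c_2\big(|\nabla v|^2+|j|^2\big)
\end{equation}
at $z$, where $c_2=c_2(d,K,R)>0$. By Step 4, \eqref{ellip} also holds
a.e.\ on $\{\chi(\varrho)=0\}$, and so it holds a.e.

Where $\nabla v=0$ we have $j=0$, and we take ${\bf A}$ to be the identity.
Elsewhere let $\Pi$ be the orthogonal projection onto $(\nabla v)^\perp$,
and set
$$ {\bf A}=\frac{j\otimes j}{-j\cdot\nabla v}+\Pi . $$
Then ${\bf A}$ is symmetric and ${\bf A}\nabla v=-j$. By \eqref{ellip},
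$|j|$ and $|\nabla v|$ are comparable and the cosine of the angle between
$-j$ and $\nabla v$ is at least $2c_2$. Hence $\xi\cdot{\bf A}\xi$ is
comparable to $(\xi\cdot j)^2/|j|^2+|\Pi\xi|^2$, and so to $|\xi|^2$, with
constants depending only on $c_2$. With \eqref{conslaw} this proves (c).
\qed

By \eqref{moser} the limit $v$ satisfies $|v|\le C_1$ on $\Gam_{1/8}$ and
$\Osc_{\Gam_\sigma}v\le C_1\sigma^\alpha$. Let $\sigma\le\frac18$ be
dyadic. Suppose that $\rho_n'=\rho_n+a_nm_n\in[\delta/2,1-\delta/2]$, and
that $m_n$ converges to a point of
$[\inf_{\Gam_\sigma}v,\sup_{\Gam_\sigma}v]$. Then \eqref{split} and
Proposition \ref{prop:comp}(a),(b) give, along the subsequence,
\begin{equation}\label{decay}
 \limsup_n\,a_n^{-2}\sE(\sigma L_n,\rho_n')\le C_2\sigma^{2\alpha}.
\end{equation}
The constants $C_1,C_2$ depend only on $d,K,R,\delta$. We use
\eqref{decay} in two regimes.

\begin{corollary}\label{cor:step}
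Given $\delta$, there exist a dyadic $\theta\le\frac18$ and an integer $n$
with the following property. Let $Q$ be $\kappa$-tame in $B_L$ and
$n$-resolved at scale $L$, let $\rho\in[\delta,1-\delta]$, and let $a>0$
satisfy
$$ \sE(L,\rho)\le a^2,\qquad n(\kappa+\log L)L^{-d}\le a^2\le n^{-2}. $$
Then there exists $\rho'\in(0,1)$ with $|\rho'-\rho|\le C_1a$ and
$\sE(\theta L,\rho')\le a^2/4$.
\end{corollary}

\proof Choose $\theta$ with $C_2\theta^{2\alpha}\le\frac18$. If no $n$ has
the stated property, there is a sequence of counterexamples satisfying
\eqref{seq}, with $a_n\to0$. Taking $m_n=v(0,0)$ in \eqref{decay} gives a
contradiction. \qed

\begin{corollary}\label{cor:first}
Given $\delta$ and a dyadic $\sigma\le\frac18$, there exists $n$ with
$2^{-n}\le\sigma$ and the following property. Let $Q$ be $\kappa$-tame in
$B_L$ and $n$-resolved at scale $L$, with $n(\kappa+\log L)\le L^d$.
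Suppose that the a.s.\ value $\rho'$ of $\be_0(B_{\sigma L})$ lies in
$[\delta,1-\delta]$. Then
$\sE(\sigma L,\rho')\le4^{d+1}C_2\sigma^{2\alpha}$.
\end{corollary}

\proof We always have $\sE(L,\frac12)\le2^d\log2$. So a sequence of
counterexamples would satisfy \eqref{seq} with $\rho_n=\frac12$ and
$a_n=2^d$. By Proposition \ref{prop:comp}(a), the numbers
$m_n=(\rho'_n-\frac12)/a_n$ converge to the average of $v(0,\cdot)$ over
$(-\sigma,\sigma)^d$. This contradicts \eqref{decay}. \qed

\section{Local equilibrium}

Fix a local function $F$ with $|F|\le1$. Iterating Corollary
\ref{cor:step} will give a mesoscopic box in which the total entropy is
only polylogarithmic. We first show that this is enough to determine the
law at a single site and time.

Let $S_t$ be the semigroup on $\{0,1\}^{B_\ell}$ with generator
$\sL^\ell=\sum_{N(e)\subset B_\ell}c_e\nabla_e$. It is reversible for
every $\nu_\rho$. We take $\ell$ large enough that $F$ is supported in
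$B_\ell$.

\begin{lemma}\label{lem:relax}
There exists $c_3=c_3(d,K,R)\in(0,1]$ such that the following hold, with
$T=c_3\ell$ and $\Phi=(S_TF)(\eta_{-T})$.\\
(a) If $P$ is a solution in $B_\ell$ then
$|E_PF(\eta_0)-E_P\Phi|\le C/\ell$.\\
(b) If $Q$ is any law with $H_{B_\ell}(-T;\rho)\le\kappa$, where
$\kappa\ge1$ and $0<\rho<1$, then
$|E_Q\Phi-\nu_\rho(F)|\le C\kappa\ell^{-1/16}$.
\end{lemma}

\proof We may assume that $\ell$ is large.

(a) The rates are bounded and of finite range. So the standard estimate
on the spread of influence \cite[Theorem I.3.9]{Li} shows that changing
$\eta(x)$ changes $S_tF(\eta)$ by at most $Ce^{c't-|x|_\infty}$, where
$c'=c'(d,K,R)$. By the martingale property,
$$ E_PF(\eta_0)-E_P\Phi=\int_0^TE_P\big[(\sL-\sL^\ell)S_tF(\eta_{-t})\big]dt. $$
Only edges within distance $R+1$ of the boundary of $B_\ell$ contribute.
If $c'c_3\le\frac12$ the right side is exponentially small in $\ell$.

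(b) Let $\mu$ be the law of $\eta_{-T}|_{B_\ell}$, so that
$E_Q\Phi=\mu(S_TF)$. We use Stein's theorem (\cite[Chapter III]{St}, or
\cite[Theorem 1.4.2]{Da} and its proof): for $q\ge2$, a symmetric Markov
semigroup extends to an analytic family of contractions on $L^q$ in the
sector $|\arg z|<\pi/q$. By Cauchy's estimate the function
$Z=t|\pd_tS_tF|$ satisfies $\|Z\|_{L^q(\nu_\rho)}\le q$ for all $q\ge2$.
Hence $\nu_\rho(e^{cZ})\le3$ for an absolute constant $c$, and the entropy
inequality gives $\mu(Z)\le C\kappa$. Therefore
\begin{equation}\label{treg}
 |\mu(S_tF)-\mu(S_TF)|\le C\kappa\ell^{-1/4},\qquad
 T-\ell^{3/4}\le t\le T .
\end{equation}

The entropy $H(\mu S_t|\nu_\rho)$ decreases at rate at least
$2K^{-1}\sum_{N(e)\subset B_\ell}D_{e,B_\ell}$, where the Dirichlet forms
now refer to $\mu S_t$. Let $k=\lfloor\ell^{1/8}\rfloor$. Then there is a
time $t$ in the interval in \eqref{treg} such that $\mu'=\mu S_t$ has
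$D_{B_k}\le C\kappa\ell^{-3/4}$, and also $H(\mu'|\nu_\rho)\le\kappa$.

By \eqref{lsi} and Pinsker's inequality, the marginal of $\mu'$ on $B_k$
is within $C(k^2\kappa\ell^{-3/4})^{1/2}$, in total variation, of the
measure which has the same law of $\be(B_k)$ and is uniform given
$\be(B_k)$. The mean of $F$ under the uniform measure with $\be(B_k)=q$ is
within $Ck^{-d}$ of $\nu_q(F)$, and
$|\nu_q(F)-\nu_\rho(F)|\le C|q-\rho|$. Finally, Hoeffding's inequality
gives $\nu_\rho(\exp(|B_k|(\be(B_k)-\rho)^2))\le3$, so that
$\mu'((\be(B_k)-\rho)^2)\le C\kappa k^{-d}$ by the entropy inequality.
Thus $|\mu'(F)-\nu_\rho(F)|\le C\kappa\ell^{-1/16}$, and (b) follows from
\eqref{treg}. \qed

\begin{proposition}\label{prop:iter}
Given $\delta$ there exist an integer $n_1$ and $\beta\in(0,\frac12)$ such
that, for each sufficiently large dyadic $L$, there is a function $\Phi_L$
of the path with $|\Phi_L|\le1$ and the following properties.\\
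(a) If $P$ is a solution in $B_L$ then
$|E_PF(\eta_0)-E_P\Phi_L|\le CL^{-\beta}$.\\
(b) Let $Q$ be $(\log L)^4$-tame in $B_L$, and $n_1$-resolved at every
dyadic scale in $[2^{n_1},L]$. Then for $\rho\in[\delta,1-\delta]$,
$$ |E_Q\Phi_L-\nu_\rho(F)|\le C\big(\sE(L,\rho)^{1/2}+L^{-\beta}\big). $$
\end{proposition}

\proof Let $\theta$, $n_1$ and $C_1$ be given by Corollary \ref{cor:step}
with $\delta/2$ in place of $\delta$. Set $L_i=\theta^iL$, and let $m$ be
the least $i$ with $4^{-i}L_i^d\le1$. Then $L_m$ is comparable to
$L^{\beta_0}$, where $\beta_0=\log4/\log(4\theta^{-d})\in(0,1)$. Let
$\Phi_L$ be the function in Lemma \ref{lem:relax} with $\ell=L_m/2$, and
let $\beta=\beta_0/20$. Part (a) follows from Lemma \ref{lem:relax}(a).

For (b) put $\kappa=(\log L)^4$ and $a=\sE(L,\rho)^{1/2}$. We may assume
that $a$ is smaller than a constant of our choice, since otherwise the
bound is trivial. Define
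$$ a_i=2^{-i}a+(2n_1\kappa L_i^{-d})^{1/2},\qquad0\le i\le m . $$
Then $a_i/2\le a_{i+1}$ and $a_i^2\ge n_1(\kappa+\log L_i)L_i^{-d}$. Also
$$ \sum_{i\le m}a_i\le2a+C(\kappa L_m^{-d})^{1/2}\le2a+CL^{-\beta}. $$
For $a$ small and $L$ large this sum is at most
$\min(1/n_1,\delta/(2C_1))$. So, starting from $\rho^{(0)}=\rho$, we can
apply Corollary \ref{cor:step} at the scales $L_0,\dots,L_{m-1}$ in turn.
We obtain $\rho^{(i)}\in[\delta/2,1-\delta/2]$ with
$$ \sE(L_i,\rho^{(i)})\le a_i^2,\qquad
 |\rho^{(i+1)}-\rho^{(i)}|\le C_1a_i . $$
By the choice of $m$ we have $L_m^d\,\sE(L_m,\rho^{(m)})\le C\kappa$.
Corollary \ref{cor:cac} at scale $L_m$ then gives
$H_{B_\ell}(-T;\rho^{(m)})\le C\kappa$. So by Lemma \ref{lem:relax}(b),
$$ |E_Q\Phi_L-\nu_{\rho^{(m)}}(F)|\le C\kappa\ell^{-1/16}\le CL^{-\beta}. $$
Since $|\nu_{\rho^{(m)}}(F)-\nu_\rho(F)|\le C\sum_ia_i$, the proof is
complete. \qed

\med{\sl Proof of Theorem \ref{thm:main}.}
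In (a) we may assume that $L$ is large. We may also assume that it is
dyadic, since replacing $L$ by the largest dyadic number below it
multiplies $\sE$ by at most $2^{d+2}$.

Fix $n\ge n_1$. Let $Y$ be the list of all the particle numbers which
occur in the definition of `$n$-resolved', at all dyadic scales in
$[2^n,L]$, together with those in the definition of `$n_1$-resolved' at
all dyadic scales in $[2^{n_1},L]$. The list has at most $C(n)\log L$
entries, each with at most $L^d+1$ values. So with $\kappa=(\log L)^3$ and
$L$ large, $Y$ has at most $e^{\kappa/2}$ values. Call $y$ {\sl typical}
if $P(Y=y)\ge e^{-\kappa}$. The other values have total probability at
most $e^{-\kappa/2}$. If $y$ is typical then $Q_y=P(\,\cdot\,|Y=y)$ is
$\kappa$-tame, and it is resolved at all the scales listed.

(a) Take $n=n_1$. By Lemma \ref{lem:el}(a) and Jensen's inequality,
$$ \sum_yP(Y=y)\,\sE^{Q_y}(L,\rho)^{1/2}\le
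 \big(\sE^P(L,\rho)+\kappa L^{-d}\big)^{1/2}. $$
Apply Proposition \ref{prop:iter}(b) to each typical $Q_y$, average over
$y$, and use Proposition \ref{prop:iter}(a). This gives \eqref{mvi}.

(b) Take $n$ to be the larger of $n_1$ and the integer in Corollary
\ref{cor:first}. Then $\Theta$ is a function $\Theta(y)$ of $Y$. Let $L$
be so large that $n(\kappa+\log L)\le L^d$ and
$\kappa\le(\log\sigma L)^4$. If $y$ is typical and
$\Theta(y)\in[\delta,1-\delta]$, then Corollary \ref{cor:first} gives
$\sE^{Q_y}(\sigma L,\Theta(y))\le C\sigma^{2\alpha}$. Hence, by
Proposition \ref{prop:iter}(b) at scale $\sigma L$,
$$ |E_{Q_y}\Phi_{\sigma L}-\nu_{\Theta(y)}(F)|\le
 C\sigma^\alpha+C(\sigma L)^{-\beta}. $$
For all other $y$ the left side is at most $2$. Averaging over $y$ and
using Proposition \ref{prop:iter}(a), we obtain \eqref{creation} for $L$
large. \qed

\section{Application to the hydrodynamic limit}

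We prove a statement which contains Theorem \ref{thm:cle}. Since it is
local, it applies equally to rates which are not translation invariant,
and to the interior of a system driven by reservoirs, whenever a law of
large numbers is available. Let $O\subset\bR^d$ be open and bounded, let
$\mathcal I$ be a bounded open interval, and let
$\rho:\mathcal I\times O\to(0,1)$ be continuous.

\begin{assumption}\label{ass}
(a) For large $N$, the process $(\eta^N_t,\,t\in N^2\mathcal I)$ solves
the martingale problem for all functions of the sites in $NO$. The rates
may depend on $N$, and satisfy \eqref{rates}.\\
(b) The convergence \eqref{hydro} holds for each $t\in\mathcal I$ and each
continuous $\vp$ with compact support in $O$.
\end{assumption}

\begin{theorem}\label{thm:gen}
Suppose Assumption \ref{ass} holds, and let $F$ be local. Then
$E\,F(\tau_x\eta^N_{N^2t})-\nu_{\rho(t,x/N)}(F)\to0$, uniformly for
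$(t,x/N)$ in compact subsets of $\mathcal I\times O$.
\end{theorem}

\proof It is enough to consider $|F|\le1$ and a sequence
$(t_N,x_N/N)\to(t_*,x_*)\in\mathcal I\times O$. Let $\rho_*=\rho(t_*,x_*)$,
and choose $\delta$ with $\rho_*\in[\delta,1-\delta]$. Let $\eps>0$ be
small, and let $L$ be the dyadic number in $(\eps N/2,\eps N]$. Move the
origin of space and time to $(N^2t_N,x_N)$. The law of the process is then
a solution in $B_{2L}$.

We have $\sE(2L,\rho_*)\le C$ for any law, so Corollary \ref{cor:cac}
gives $\int_{-L^2}^0D_{B_L}\le CL^d$. Divide $B_L$ into cubes $b$ of side
$\sigma L$, where $\sigma$ is dyadic. By Lemma \ref{lem:el}(c),
$$ \sE(L,\rho_*)\le C\sigma^2+\frac C{L^2}\int_{-L^2}^0
 \max_bE\big(\be_t(b)-\rho_*\big)^2dt+o(1). $$
At each macroscopic time, Assumption \ref{ass}(b) implies that the
empirical density of a cube is close in probability to the mean of $\rho$
over the rescaled cube. This holds uniformly over cubes of side at least
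$\sigma\eps N/2$ in a compact part of $O$, by approximation with finitely
many test functions. So by dominated convergence
$$ \limsup_N\sE(L,\rho_*)\le C\sigma^2+C\omega(\eps)^2, $$
where $\omega(\eps)$ is the oscillation of $\rho$ on the
$2\eps$-neighbourhood of $(t_*,x_*)$ in the supremum norm. Let
$\sigma\to0$. Theorem \ref{thm:main}(a) now gives
$$ \limsup_N\big|E\,F(\tau_{x_N}\eta^N_{N^2t_N})-\nu_{\rho_*}(F)\big|
 \le C\omega(\eps), $$
with $C$ independent of $\eps$. Let $\eps\to0$. \qed

\med{\sl Proof of Theorem \ref{thm:cle}.}
Extend $\eta^N$ periodically to $\bZ^d$. Let $O$ be any open cube of side
$\frac12$, and let $\mathcal I=(T_1/2,2T_2)$. Then Assumption \ref{ass}(a)
holds, and (b) is \eqref{hydro}. The torus is covered by compact subsets
of finitely many such cubes, so \eqref{cle} follows from Theorem
\ref{thm:gen}. \qed

\section{Invariant measures}

The process on $\bZ^d$ exists by \cite[Chapter I]{Li}, and its law is a
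solution in every box.

\med{\sl Proof of Theorem \ref{thm:inv}.}
Let $F$ be local with $|F|\le1$, and let $F'$ be obtained from $F$ by a
permutation of finitely many sites. Then $\nu_q(F')=\nu_q(F)$ for all
$q\in[0,1]$. Let $\eps>0$. By hypothesis there exists $\delta>0$ such that
$\mu(\be(B_k)\notin[\delta,1-\delta])\le\eps$ for all large $k$. Apply
Theorem \ref{thm:main}(b) to the stationary process, for $F$ and for $F'$,
with $L$ large. Subtracting, we obtain
$$ |\mu(F)-\mu(F')|\le C\sigma^\alpha+4\eps, $$
where $C$ and $\alpha$ do not depend on $\sigma$. Letting $\sigma\to0$ and
then $\eps\to0$ shows that $\mu$ is exchangeable. The result follows from
de Finetti's theorem. \qed

\appendix
\section{Appendix}

Here we prove Proposition \ref{prop:cac}. Write $R_1=R+1$ and
$H_U=H_U(t;p)$. For an edge $e=\{x,y\}\subset B_L$ put
$$ Z_e(\eta)=-\pd_e\lambda\,(\eta(x)-\eta(y)). $$
Thus $Z_e=-\nabla_e\log\nu_p^U$ whenever $e\subset U$. We have
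$|Z_e|\le g$ and $E_Q[c_eZ_e]=-J_e\,\pd_e\lambda$.

We may assume that $\mu_t^{B_L}$ is bounded below by a positive constant.
To see this, let $P'$ be the solution in which only the edges meeting
$B_L$ are used, started from the uniform law on $B_L$. Then
$(1-\eps)Q+\eps P'$ is $\kappa$-tame and has this property, and both sides
of \eqref{cac} are continuous as $\eps\to0$. Note also that
$t\mapsto\mu_t^{B_L}$ is Lipschitz, since $Q\le e^\kappa P$ and the jump
rates are bounded. For $B\subset B_L$ let $f_B=\mu_t^B/\nu_p^B$.

The first lemma controls an edge near the boundary of $B$.

\begin{lemma}\label{lem:bd}
Let $B\subset B_L$, $e\subset B_L$, $U=B\cup N(e)$ and
$X=\nabla_e\log f_B$. Set $D=D_{e,U}$ and $\Xi=D+(H_U-H_B)+g^2$. Then for
$0<\eps\le\frac14$,
$$ \eps^{-1}E_Q\big[c_e(e^{\eps X}-1)\big]\le
 C\big(\sqrt{D\,\Xi}+\eps\,\Xi\big). $$
\end{lemma}

\proof Let $m=\mu_t^U$ and $\tilde m=\mu_t^B\otimes\nu_p^{U\setminus B}$,
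and write $m^e(\xi)=m(\xi^e)$. Then $m\le C\tilde m$,
$H(m|\tilde m)=H_U-H_B$, and $X=\log(\tilde m^e/\tilde m)+Z_e$. Since the
squared Hellinger distance is at most the relative entropy, the triangle
inequality gives
$$ \sum_\xi\big(\sqrt{\tilde m^e}-\sqrt{\tilde m}\big)^2\le
 C\big(D+H_U-H_B\big). $$
So the function
$V=\sqrt{\tilde m}\,(e^{X/2}-1)=e^{Z_e/2}\sqrt{\tilde m^e}-\sqrt{\tilde m}$
satisfies $\sum_\xi V^2\le C\Xi$.

Group the configurations into pairs $\{\xi,\xi^e\}$. We have
$X(\xi^e)=-X(\xi)$, so we can label each pair so that $X(\xi)\ge0$. The
rate $c_e$ is the same at both members, and the pair contributes $c_e$
times
\begin{align*}
 \frac{m(e^{\eps X}-1)+m^e(e^{-\eps X}-1)}\eps
 &=\frac{(m-m^e)(1-e^{-\eps X})+m(e^{\eps X}-1)(1-e^{-\eps X})}\eps\\
 &\le(m-m^e)_+X+\eps\,mX^2e^{X/4}.
\end{align*}
Now $(m-m^e)_+\le2\sqrt m\,|\sqrt m-\sqrt{m^e}|$. Also, for $X\ge0$ we
have $X\le Xe^{X/8}\le C(e^{X/2}-1)$. As $m\le C\tilde m$, the last line is
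at most $C|\sqrt m-\sqrt{m^e}|\,V+C\eps V^2$. Sum over the pairs and use
Cauchy--Schwarz. \qed

\med{\sl Proof of Proposition \ref{prop:cac}.}
For $0\le r\le L-1$ set
$$ w_r=\Big(1-\frac rL\Big)^{d+1}-\Big(1-\frac{r+1}L\Big)^{d+1}
 \le\frac{d+1}L\Big(1-\frac rL\Big)^d . $$
These weights sum to $1$. Let $G_t=\gamma\sum_rw_r\log f_{B_r}$ and
$\sH(t)=\sum_rw_rH_{B_r}(t;p)$. Then $E_QG_t(\eta_t)=\gamma\sH(t)$. Also
$E_Q(\pd_tG_t)(\eta_t)=0$ for a.e.\ $t$, since each $\mu^{B_r}_t$ has total
mass $1$. So \eqref{mart} gives
\begin{equation}\label{A1}
 \sH(t)-\sH(s)\le\frac\kappa\gamma+\int_s^t\sum_e\gamma^{-1}
 E_Q\big[c_e(e^{\nabla_eG}-1)\big]dt'.
\end{equation}

Fix an edge $e$ which meets $B_{L-1}$; other edges do not contribute. Let
$X_r=\nabla_e\log f_{B_r}$, which vanishes unless $e$ meets $B_r$. Call
$r$ {\sl inner} if $N(e)\subset B_r$, and {\sl marginal} if $e$ meets
$B_r$ but $r$ is not inner. If $e$ meets $B_r$ then
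$N(e)\subset B_{r+R_1}$, so at most $R_1$ values of $r$ are marginal. The
inner weights sum to $\psi_e$. For inner $r$ we have $X_r=X_r^0+Z_e$, where
$X^0_r=\nabla_e\log\mu_t^{B_r}$. Thus, with $\eps_r=3R_1\gamma w_r\le\frac14$,
$$ \nabla_eG=\sum_{r\ {\rm inner}}\frac{w_r}3\,(3\gamma X_r^0)
 +\frac{\psi_e}3\,(3\gamma Z_e)
 +\sum_{r\ {\rm marginal}}\frac1{3R_1}\,(\eps_rX_r). $$
The coefficients sum to at most $1$. By convexity of $z\mapsto e^z-1$,
\begin{equation}\label{A2}
 \frac{e^{\nabla_eG}-1}\gamma\le
 \sum_{r\ {\rm inner}}w_r\frac{e^{3\gamma X^0_r}-1}{3\gamma}
 +\psi_e\frac{e^{3\gamma Z_e}-1}{3\gamma}
 +\sum_{r\ {\rm marginal}}w_r\frac{e^{\eps_rX_r}-1}{\eps_r}.
\end{equation}
We multiply by $c_e$, take expectations, and treat the three terms in turn.

The function $\eps\mapsto(e^{\eps X}-1)/\eps$ is increasing, and
$3\gamma\le\frac12$. For inner $r$ the rate $c_e$ is a function of
$\eta|_{B_r}$. So, writing $m=\mu_t^{B_r}$ and using \eqref{rates},
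$$ E_Q\Big[c_e\frac{e^{3\gamma X^0_r}-1}{3\gamma}\Big]
 \le2\sum_\xi c_e\big(\sqrt{m\,m^e}-m\big)
 =-\sum_\xi c_e\big(\sqrt{m^e}-\sqrt m\big)^2 . $$
The first term in \eqref{A2} therefore contributes at most $-\Delta_e$,
where
$$ \Delta_e=K^{-1}\sum_{r\ {\rm inner}}w_rD_{e,B_r}. $$
The second term contributes at most
$\psi_e(-J_e\,\pd_e\lambda+C\gamma g^2)$.

Now let $r$ be marginal. Put $U=B_r\cup N(e)$, $D=D_{e,U}$ and
$h_{e,r}=H_U-H_{B_r}$. By Lemma \ref{lem:bd}, and as $\eps_r\le w_r\le1$,
the contribution of $r$ is at most
\begin{equation}\label{A3}
 Cw_rD+Cw_r\sqrt{D(h_{e,r}+g^2)}+Cw_r^2(h_{e,r}+g^2).
\end{equation}
Suppose first that $L-r\ge C_0$, where $C_0\ge2R_1$ is a large constant.
Let $\omega_r=\sum_{r'\ge r+R_1}w_{r'}=(1-(r+R_1)/L)^{d+1}$. Every
$r'\ge r+R_1$ is inner and has $B_{r'}\supset U$. Hence
$\Delta_e\ge K^{-1}\omega_rD$. Also
$$ w_r/\omega_r\le C/(L-r),\qquad w_r^2/\omega_r\le CL^{-2}. $$
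So if $C_0$ is large enough then, by Young's inequality, \eqref{A3} is at
most
$$ \frac{\Delta_e}{2R_1}+\frac C{L^2}(h_{e,r}+g^2). $$
For fixed $r$, the edges for which $r$ is marginal can be divided into at
most $C$ classes, within each of which the sets $N(e)$ are disjoint. Given
$\eta|_{B_r}$, relative entropy with respect to a product measure is
superadditive over disjoint sets. Hence
$\sum_eh_{e,r}\le C(H_{B_{r+R_1}}-H_{B_r})$, and summing over
$r\le L-C_0$ gives at most $CH_{B_L}$.

If instead $L-r<C_0$, then $w_r\le CL^{-d-1}$, while $D$ and $h_{e,r}$ are
bounded by $C$. There are at most $CL^{d-1}$ such pairs $(e,r)$, so their
total contribution is at most $CL^{-2}$.

Collecting these estimates, the integrand in \eqref{A1} is at most
$$ -\frac12\sum_e\Delta_e-\sum_e\psi_eJ_e\,\pd_e\lambda
 +\frac C{L^2}\big(H_{B_L}+1\big)+C(\gamma+L^{-2})g^2L^d . $$
Every $r\ge3L/4$ is inner for all $e\subset B_{L/2}$, and these $r$ have
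total weight at least $8^{-d-1}$. Hence
$\sum_e\Delta_e\ge K^{-1}8^{-d-1}D_{B_{L/2}}$, and
$8^{-d-1}H_{B_{L/2}}\le\sH\le H_{B_L}$. Since $t-s\le L^2$ and
$\kappa\ge1$, we obtain \eqref{cac} with $c_0=(2K)^{-1}8^{-d-1}$. \qed

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the
theory of homogenization. {\it Comm. Pure Appl. Math.} {\bf 40} (1987).

\bibitem{BH} M. T. Barlow and B. M. Hambly. Parabolic Harnack inequality
and local limit theorem for percolation clusters. {\it Electron. J.
Probab.} {\bf 14} (2009).

\bibitem{Be} C. Bernardin. Regularity of the diffusion coefficient for
lattice gas reversible under Bernoulli measures. {\it Stochastic Process.
Appl.} {\bf 101} (2002).

\bibitem{CMR} N. Cancrini, F. Martinelli and C. Roberto. The logarithmic
Sobolev constant of Kawasaki dynamics under a mixing condition revisited.
{\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 38} (2002).

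\bibitem{Da} E. B. Davies. {\it Heat Kernels and Spectral Theory.}
Cambridge Univ. Press, 1989.

\bibitem{DIPP} A. De Masi, N. Ianiro, A. Pellegrinotti and E. Presutti. A
survey of the hydrodynamical behavior of many-particle systems. In {\it
Nonequilibrium Phenomena II}, North-Holland, 1984.

\bibitem{ELS} G. Eyink, J. L. Lebowitz and H. Spohn. Hydrodynamics of
stationary non-equilibrium states for some stochastic lattice gas models.
{\it Comm. Math. Phys.} {\bf 132} (1990).

\bibitem{Fr} J. Fritz. On the diffusive nature of entropy flow in infinite
systems: remarks to a paper by Guo--Papanicolaou--Varadhan. {\it Comm.
Math. Phys.} {\bf 133} (1990).

\bibitem{FGW} T. Funaki, C. Gu and H. Wang. Quantitative homogenization
and hydrodynamic limit of non-gradient exclusion process. Preprint, 2024.

\bibitem{FUY} T. Funaki, K. Uchiyama and H.-T. Yau. Hydrodynamic limit for
lattice gas reversible under Bernoulli measures. In {\it Nonlinear
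Stochastic PDEs}, IMA Vol. Math. Appl. {\bf 77}, Springer, 1996.

\bibitem{Ge} H.-O. Georgii. {\it Canonical Gibbs Measures.} Lecture Notes
in Math. {\bf 760}, Springer, 1979.

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative
homogenization of interacting particle systems. {\it Ann. Probab.}
{\bf 50} (2022).

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan.
Nonlinear diffusion limit for a system with nearest neighbor interactions.
{\it Comm. Math. Phys.} {\bf 118} (1988).

\bibitem{HS} R. A. Holley and D. W. Stroock. In one and two dimensions,
every stationary measure for a stochastic Ising model is a Gibbs state.
{\it Comm. Math. Phys.} {\bf 55} (1977).

\bibitem{KL} C. Kipnis and C. Landim. {\it Scaling Limits of Interacting
Particle Systems.} Springer, 1999.

\bibitem{La} C. Landim. Conservation of local equilibrium for attractive
particle systems on $\bZ^d$. {\it Ann. Probab.} {\bf 21} (1993).

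\bibitem{Li} T. M. Liggett. {\it Interacting Particle Systems.} Springer,
1985.

\bibitem{Mo} J. Moser. A Harnack inequality for parabolic differential
equations. {\it Comm. Pure Appl. Math.} {\bf 17} (1964); correction,
{\bf 20} (1967).

\bibitem{Sp} H. Spohn. {\it Large Scale Dynamics of Interacting
Particles.} Springer, 1991.

\bibitem{St} E. M. Stein. {\it Topics in Harmonic Analysis Related to the
Littlewood--Paley Theory.} Princeton Univ. Press, 1970.

\bibitem{VY} S. R. S. Varadhan and H.-T. Yau. Diffusive limit of lattice
gas with mixing conditions. {\it Asian J. Math.} {\bf 1} (1997).

\bibitem{Y1} H.-T. Yau. Relative entropy and hydrodynamics of
Ginzburg--Landau models. {\it Lett. Math. Phys.} {\bf 22} (1991).

\bibitem{Y2} H.-T. Yau. Logarithmic Sobolev inequality for lattice gases
with mixing conditions. {\it Comm. Math. Phys.} {\bf 181} (1996).

\end{thebibliography}

\end{document}
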